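\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}
\usepackage{thmtools}
\usepackage{thm-restate}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\seq}{\subseteq}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ceil}[1]{{\lceil#1\rceil}}
\newcommand{\floor}[1]{{\lfloor#1\rfloor}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\crefname{claim}{Claim}{Claims}

\title{Almost Linear Space and Sublinear Query Time\\ for Every Linear Problem}
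\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
A random static data structure problem with $n$ inputs and $m$ queries needs either space close to~$m$ or query time close to~$n$. The standard candidates for an explicit problem of this kind are linear, and a random linear problem was believed to be about as hard as a random problem. We show that this belief is false. For all constants $C$ and $\eps>0$ there is $\gamma>0$ such that \emph{every} linear problem with $m\leq n^C$ queries has a non-adaptive data structure in the cell probe model with space $s=O(n^{1+\eps})$ and query time $t=O(n^{1-\gamma})$. In contrast, for most linear problems over~$\F_2$, a linear data structure with this query time needs space $s>m/2$.

The same upper bound holds whenever the answers are polynomials of constant degree in the input. It also holds for range counting in an arbitrary set system of polynomial size, and for $k$SUM-Indexing for every constant~$k$.
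\end{abstract}

\section{Introduction}
A \emph{static data structure problem} with $n$ inputs and $m$ queries is a function $f\colon\Sigma^n\times[m]\to G$, where $\Sigma$ and $G$ are finite sets. A solution in the cell probe model has two parts. The first turns an input $x\in\Sigma^n$ into a memory of $s$ cells. The second receives a query $q\in[m]$, reads at most $t$ cells, and must output $f(x,q)$. Computation is free in both parts. The data structure is \emph{non-adaptive} if the set of cells that are read depends only on~$q$. In this paper a cell holds one bit, so our upper bounds apply to every word size. A problem is \emph{linear} if $\Sigma=G=\F$ is a finite field and $f(x,q)=(Mx)_q$ for a matrix $M\in\F^{m\times n}$.

There are two obvious ways to solve a problem over $\F_2$:
\begin{itemize}
    \item Tabulate all the answers, which gives $s=m$ and $t=1$.
    \item Keep only the input and read all of it, which gives $s=n$ and $t=n$.
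\end{itemize}
Miltersen~\cite{Mil93} showed by counting that most problems admit nothing substantially better: space $s\leq m/2$ forces query time $t\geq n-O(\log\log m)$. Finding an explicit problem that behaves in this way is the central goal of the area, and the known bounds are far from it. Siegel's cell sampling argument~\cite{Sie04} gives $s\geq\widetilde\Omega(n\cdot(m/n)^{1/t})$. Golovnev, Gur, and Shinkar~\cite{GGS23} raised the exponent to $1/(t-1)$ for non-adaptive data structures. For small word size it was raised to $2/t$, and slightly beyond, by Korten, Pitassi, and Impagliazzo~\cite{KPI25} and by Guruswami, Lyu, and Yuan~\cite{GLY25}.

The basic hard instance in this line of work is a linear map whose outputs are $k$-wise independent. Linear problems are natural candidates, because counting shows that most of them are almost maximally hard for \emph{linear} data structures (see \cref{prop:counting}). Moreover, it is a long-standing belief that non-linear operations do not help much in computing linear maps. Jukna and Schnitger~\cite{JS11} stated this as a conjecture about circuits, and its version for data structures is discussed in~\cite[Section~2]{DGW19} and in~\cite{Ko25}. As evidence for it, Ko~\cite{Ko25} proved that a random linear problem over $\F_2$ with $m=\poly(n)$ requires $t\geq\Omega(\log(m/s))$.

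\paragraph{Our results.}
We prove that no linear problem with polynomially many queries is as hard as a random problem. However large the polynomial is, almost linear space is enough to save a polynomial factor in the query time.

The result holds for a much larger class. Let $G$ be a finite abelian group. We say that a problem $f\colon\Sigma^n\times[m]\to G$ has \emph{degree $h$} if it can be written as
\begin{equation}\label{eq:degree}
    f(x,q)=\sum_{i_1,\dots,i_h\in[n]} f_{q,i_1,\dots,i_h}(x_{i_1},\dots,x_{i_h})
\end{equation}
for arbitrary functions $f_{q,i_1,\dots,i_h}\colon\Sigma^h\to G$. Linear problems have degree one. If every answer is a polynomial of degree at most $h$ in the input, then the problem has degree~$h$.

\begin{restatable}{theorem}{mainthmds}\label{thm:main_ds}
For all integers $h,C\geq1$ and every $\eps>0$ there exists $\gamma>0$ with the following property. Every problem $f\colon\Sigma^n\times[m]\to G$ of degree $h$ with $|\Sigma|,|G|,m\leq n^C$ has a deterministic non-adaptive data structure with
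\[
    s=O(n^{1+\eps})\qquad\text{and}\qquad t=O(n^{1-\gamma})\,.
\]
In particular, this holds for every linear problem with at most $n^C$ queries over a field of size at most~$n^C$.
\end{restatable}

For an arbitrary linear problem over $\F_2$ and space $n^{1+\eps}$, the best earlier bound that we know of is $t=O(n/\log n)$, obtained by storing all parities of short blocks of the input~\cite{ADKF70}. Together with \cref{prop:counting}, \cref{thm:main_ds} refutes the belief that linear data structures are nearly optimal for linear problems. Indeed, for a random matrix with $n^C$ rows and query time $O(n^{1-\gamma})$, non-linear data structures need space $O(n^{1+\eps})$ and linear ones need space $\Omega(n^C)$. Applications to range counting, nearest neighbor search, $k$SUM-Indexing, and graph distances appear at the end of \cref{sec:ds}.

\cref{thm:main_ds} follows from a stronger statement, in which almost all of the memory is independent of the problem. There is one sketch of the input that answers every problem of degree $h$ up to an error vector lying in a fixed subspace of small dimension.

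\begin{restatable}{theorem}{mainthm}\label{thm:main_sketch}
For all integers $h,C\geq1$ and every $\eps\in(0,1]$ there exists $\gamma\in(0,1/2]$ such that the following holds for all large enough~$n$. Let $|\Sigma|,m\leq n^C$, and let $p>n$ be a prime. Then there exist
\begin{itemize}
    \item a map $z\colon\Sigma^n\to\F_p^{s}$ with $s\leq n^{1+\eps}$,
    \item sets $S_1,\dots,S_m\seq[s]$ of size at most $n^{1-\gamma}$, and
    \item a subspace $W\seq\F_p^m$ of dimension at most $n^{\eps}$
\end{itemize}
such that for every problem $f\colon\Sigma^n\times[m]\to\F_p$ of degree $h$ there are functions $g_1,\dots,g_m$ satisfying
\[
    \Bigl(f(x,q)-g_q\bigl(z(x)|_{S_q}\bigr)\Bigr)_{q\in[m]}\in W\qquad\text{for all }x\in\Sigma^n\,.
\]
\end{restatable}

These are upper bounds on the number of probes, and they say nothing about running time on a RAM. The constant $\gamma$ is small and tends to zero as $C$ grows. We do not improve the explicit lower bounds, and it remains open whether some linear problem requires $t\geq n^{\Omega(1)}$ at almost linear space.

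\paragraph{Comparison to earlier upper bounds.}
Earlier data structures with almost linear space and polynomially sublinear query time use special structure in the queries, such as bounded VC dimension~\cite{CW89} or the algebra of polynomial evaluation~\cite{KU11}. A random matrix has neither. The data structure of Kedlaya and Umans~\cite{KU11} is the best-known example of a non-linear solution to a linear problem.

Our proof builds on the private simultaneous messages protocol of Ball, Podolskii, and Prior~\cite{BPP26}. They expand a function in the characters of a public string, and lower the degree of this expansion in stages. Each stage applies a polynomial that is flat at the Boolean points to noisy copies of hidden bits. We take this scheme from their work, with the query as the public string. In~\cite{BPP26} the goal is privacy, so the noise consists of fresh random pads, and every hidden bit has many words of its own. We need the opposite: far fewer words than bits. Therefore we let the input bits serve as pads for one another, and our main task is to control the effect of the resulting noise.

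Here is the idea. Identify the queries with the points $q\in\{\pm1\}^\kappa$, where $\kappa=O(\log n)$, and write $f(x,q)=\sum_T c_T(x)\chi_T(q)$, where $\chi_T(q)=\prod_{i\in T}q_i$. There are few small sets $T$, so a query can afford to read all of their coefficients. Consider then a term $y\chi_T$, where $y$ is an input bit and $T$ is large. The query reads words of the form $v=\sum_{A}y_A\chi_A(q)$, each of which mixes $n^{\Omega(1)}$ input bits. If $y=y_A$, then
\[
    \chi_A\cdot v=y+\sum_{A'\neq A}y_{A'}\chi_{A\sd A'}
\]
is a noisy copy of $y$. We arrange that $A\seq T$, that every $A'$ misses at least half of $A$, and that $A'\setminus A$ lies in a small set $u$ which depends only on the position of~$y$. Multiplying $\chi_T$ by one noise term need not lower its degree. But multiplying it by many noise terms with disjoint sets $A$ deletes many elements of $T$, while all the insertions are confined to~$u$. Since $y$ is a bit, noisy copies of it can be combined so that only such products remain. For example, if $v_b=y+Z_b$, then $v_1v_2+v_1v_3+v_2v_3-2v_1v_2v_3$ equals $y$ plus terms that contain at least two of the $Z_b$.

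The resulting query functions are polynomials of large constant degree, with many more coefficients than a row of~$M$. The following standard counting argument shows that long descriptions cannot be avoided.

\begin{proposition}\label{prop:counting}
Let $s\leq m/2$, and let $\cQ$ be a set of at most $2^{n/3}$ functions $\{0,1\}^s\to\{0,1\}$. At most a $2^{-mn/6}$ fraction of the matrices $M\in\F_2^{m\times n}$ have a data structure with space $s$ in which every query is answered by a function from~$\cQ$. In particular, for most matrices, answering queries by parities of at most $t$ cells requires $t>n/(3\log(s+1))$.
\end{proposition}
\begin{proof}
The matrix is determined by the $m$ query functions and by the contents of the memory on the $n$ unit vectors. This leaves at most $2^{mn/3}\cdot2^{sn}\leq2^{5mn/6}$ matrices. For the second statement, there are at most $(s+1)^t$ parities of at most $t$ cells.
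\end{proof}

\section{Preliminaries}
We write $\log$ for the binary logarithm and $H$ for the binary entropy function. For $0<\delta\leq1/2$ we have $\delta\leq H(\delta)$, and the set $[\kappa]$ has at most $2^{H(\delta)\kappa}$ subsets of size at most $\delta\kappa$.

Let $p$ be an odd prime. For $T\seq[\kappa]$, the character $\chi_T\colon\{\pm1\}^\kappa\to\F_p$ is $\chi_T(q)=\prod_{i\in T}q_i$. The characters span all functions from $\{\pm1\}^\kappa$ to $\F_p$. They satisfy $\chi_T\chi_{T'}=\chi_{T\sd T'}$, where $\sd$ denotes symmetric difference.

The next claim recovers a product of $d$ bits from $3d$ noisy copies of each bit, up to terms of high order in the noise. The polynomial $Q$ in its proof is the flat extension of the product from~\cite[Lemma~7]{BPP26}, and we include its construction for completeness. We then polarize $Q$, so that no monomial uses the same copy twice.

\begin{claim}\label{claim:flat}
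Let $d\geq1$, and let $p>3d$ be a prime. There are polynomials $P$ and $R$ over $\F_p$ such that for all $y\in\{0,1\}^d$ and all $Z\in\F_p^{3d\times d}$,
\begin{equation}\label{eq:flat}
    P\Bigl((y_i+Z_{b,i})_{b\in[3d],\,i\in[d]}\Bigr)=y_1\cdots y_d+R(y,Z)\,.
\end{equation}
Every monomial of $R$ has total degree at most $3d$, and is the product of a monomial in $y$ and a monomial $\prod_{b\in B}Z_{b,i_b}$, where $B\seq[3d]$ and $|B|\geq d$.
\end{claim}
\begin{proof}
Call a polynomial $Q(Y_1,\dots,Y_d)$ \emph{flat} if for every $y\in\{0,1\}^d$, all monomials of the polynomial $Q(y+X)-y_1\cdots y_d$ in the variables $X_1,\dots,X_d$ have degree at least~$d$. By the Chinese remainder theorem, there is a univariate polynomial $\varphi$ with $\varphi\equiv0\pmod{Y^d}$ and $\varphi\equiv1\pmod{(Y-1)^d}$. The product $\varphi(Y_1)\cdots\varphi(Y_d)$ is flat.

Suppose that a flat polynomial contains a monomial $\prod_iY_i^{c_i}$ of degree at least $3d$. Then $\sum_i\floor{c_i/2}\geq d$, so this monomial equals $\nu\cdot Y_{i_1}^2\cdots Y_{i_d}^2$ for a monomial $\nu$ and not necessarily distinct indices $i_1,\dots,i_d$. The polynomial $\nu\cdot\prod_{j=1}^d(Y_{i_j}^2-Y_{i_j})$ vanishes to order at least $d$ at every Boolean point. Subtracting a suitable multiple of it preserves flatness, and replaces the monomial by monomials of lower degree. Repeating this step, we obtain a flat polynomial $Q$ of degree less than~$3d$.

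Define a linear map $\Pi$ on the polynomials of degree at most $3d$ in $d$ variables by
\[
    \Pi(Y_{i_1}\cdots Y_{i_c})=\frac{(3d-c)!}{(3d)!}\sum_{\pi}Y_{\pi(1),i_1}\cdots Y_{\pi(c),i_c}\,,
\]
where $\pi$ ranges over the injections $[c]\to[3d]$. This average is defined because $p>3d$. Let $P=\Pi Q$. For every injection $\pi$ we have
\[
    \prod_{j\in[c]}\bigl(y_{i_j}+Z_{\pi(j),i_j}\bigr)=\sum_{J\seq[c]}\ \prod_{j\notin J}y_{i_j}\prod_{j\in J}Z_{\pi(j),i_j}\,,
\]
and all injections $J\to[3d]$ have the same number of extensions to $[c]$. Hence $\Pi$ commutes with translation: the left-hand side of~\eqref{eq:flat} is obtained by applying $\Pi$ to the polynomial $X\mapsto Q(y+X)$ and evaluating the result at~$Z$.

Write $Q(y+X)=\sum_cQ_c(y,X)$, where $Q_c$ is homogeneous of degree $c$ in $X$. For Boolean $y$, flatness gives $Q_0=y_1\cdots y_d$ and $Q_c=0$ for $0<c<d$. Therefore \eqref{eq:flat} holds with $R=\sum_{c\geq d}\Pi Q_c$, where $\Pi$ acts on the variables~$X$. The monomials of $R$ have the required form, since $\Pi$ preserves degrees and uses every index $b$ at most once in each monomial.
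\end{proof}

\section{A universal sketch}
We start with the combinatorial structure that decides which input bits share a word. Fix integers $a,\omega,\kappa$, and let $\cU$ be the family of all subsets of $[\kappa]$ of size~$\omega$. An \emph{$a$-packing} is a pair $(\Omega,\cA)$, where $\Omega\seq[\kappa]$ has size $\omega+a$, and $\cA$ is a family of subsets of $\Omega$ of size $a$, any two of which have at most $a/2$ common elements. (Thus $\cA$ is a design in the sense of~\cite{NW94}.) The input bits will be indexed by the sets in $\cU$, and the word of a packing will mix the bits with indices $\Omega\setminus A$ for $A\in\cA$. The point of the next lemma is that far fewer than $|\cU|$ packings are needed when $\omega$ is much larger than~$a$.

\begin{lemma}\label{lem:packings}
Let $a,\omega,\lambda,\kappa$ be positive integers with $2a\leq\omega\leq\lambda\leq\kappa/2$. There is a set $\cP$ of $a$-packings of size
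\[
    |\cP|\leq3\kappa\cdot|\cU|\cdot\left(\frac{4\kappa}{\lambda}\sqrt{\frac{a}{\omega}}\right)^{a}
\]
with the following property. For every $u\in\cU$ and every $T\seq[\kappa]\setminus u$ with $|T|\geq\lambda$, there are $(\Omega,\cA)\in\cP$ and $A\in\cA$ such that $A\seq T$ and $\Omega\setminus A=u$.
\end{lemma}
\begin{proof}
Let $\Omega_0=[\omega+a]$, and let $(\Omega_0,\cA_0)$ be an $a$-packing with $\cA_0$ maximal under inclusion. A uniformly random $a$-subset of $\Omega_0$ contains $c$ given elements with probability at most $(a/\omega)^c$. Hence it meets a given $a$-set in more than $a/2$ elements with probability at most $2^a(a/\omega)^{a/2}$. By maximality, every $a$-subset of $\Omega_0$ meets some member of $\cA_0$ in more than $a/2$ elements. Therefore $|\cA_0|\geq2^{-a}(\omega/a)^{a/2}$.

Let $(\Omega,\cA)$ be the image of $(\Omega_0,\cA_0)$ under a uniformly random permutation $\pi$ of $[\kappa]$, and fix $u$ and $T$ as in the statement. For each $A_0\in\cA_0$, the probability that $\pi(\Omega_0\setminus A_0)=u$ and $\pi(A_0)\seq T$ is
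\[
    \frac1{|\cU|}\cdot\binom{|T|}{a}\Big/\binom{\kappa-\omega}{a}\geq\frac1{|\cU|}\left(\frac{\lambda-a}{\kappa}\right)^a\geq\frac1{|\cU|}\left(\frac{\lambda}{2\kappa}\right)^a\,.
\]
These events are disjoint for different sets $A_0$. So the random packing works for the pair $(u,T)$ with probability at least
\[
    \theta=\frac1{|\cU|}\left(\frac{\lambda}{4\kappa}\sqrt{\frac{\omega}{a}}\right)^a\,,
\]
and in particular $\theta\leq1$. Let $\cP$ consist of $\ceil{2\kappa/\theta}\leq3\kappa/\theta$ independent random packings. There are at most $3^\kappa$ pairs $(u,T)$, so $\cP$ fails for some pair with probability at most $3^\kappa\exp(-2\kappa)<1$.
\end{proof}

We now define the sketch. Fix $h,C,\eps$ as in \cref{thm:main_sketch}.

\paragraph{Parameters.}
We choose the following constants in order. They depend only on $h$, $C$, and $\eps$.
\begin{itemize}
    \item Let $\delta\in(0,1/2]$ satisfy $H(\delta)\leq\eps/(2C)$.
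    \item Let $r$ be the least integer with $(1+\frac1{100h})^{-r}\leq\delta$. This is the number of stages.
    \item Let $\alpha>0$ satisfy $\alpha\leq\delta/(200h^2)$ and $rH(\alpha)\leq1/(2C)$.
    \item Let $\eta=\delta/(16h\cdot3^r)$, and let $d$ be a positive integer with $16/(\delta\sqrt{\alpha d})\leq2^{-2/\eta}$.
\end{itemize}
From now on $n$ is large enough in terms of these constants. Set
\[
    \kappa=\ceil{C\log n}\,,\qquad\omega=\floor{\alpha\kappa}\,,\qquad\lambda=\ceil{\delta\kappa/4}\,,
\]
and for $0\leq j\leq r$ set
\[
    \tau_j=\left(1+\frac1{100h}\right)^{-j}\kappa\,,\qquad d_j=3^jd\,,\qquad a_j=\left\lfloor\frac{\tau_j}{4hd_j}\right\rfloor\,.
\]
After stage $j$, the degree in the query will be at most $\tau_j$. Note that $\tau_0=\kappa$, that $\tau_r\leq\delta\kappa$, and that $p>n>d_r$. Since $\kappa\leq2C\log n$, we have
\begin{equation}\label{eq:sizes}
    2^{2\omega}\leq2^{H(\delta)\kappa}\leq n^\eps\qquad\text{and}\qquad|\cU|^r\leq2^{rH(\alpha)\kappa}\leq n\,.
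\end{equation}
For $j\in[r]$, the choices of $r$ and $\alpha$ give
\begin{equation}\label{eq:stage}
    \tau_j\geq\frac{\delta\kappa}2\,,\qquad h\omega\leq\frac{\tau_j}{100h}\,,\qquad a_j\geq\frac{\tau_j}{8hd_j}\geq\frac{\eta\kappa}{d}\,.
\end{equation}
Moreover, $a_j\leq\kappa/(12d)$ and $\omega\geq\alpha\kappa/2$, so
\[
    \frac{4\kappa}{\lambda}\sqrt{\frac{a_j}{\omega}}\leq\frac{16}{\delta\sqrt{\alpha d}}\leq2^{-2/\eta}\,.
\]
This implies $2a_j\leq\omega$, and we also have $\omega\leq\lambda\leq\kappa/2$. For every $j\in[r]$, let $\cP_j$ be the set of $a_j$-packings given by \cref{lem:packings}. By the last inequality in~\eqref{eq:stage},
\begin{equation}\label{eq:few-packings}
    |\cP_j|\leq3\kappa\cdot|\cU|\cdot2^{-2\kappa/d}\,.
\end{equation}

\paragraph{Bits, clusters, and lines.}
Since $|\Sigma|\leq2^\kappa$, we can write every symbol with $d$ digits in base $2^{\ceil{\kappa/d}}$. For each of the $d$ digits of $x_i$ and each possible value of this digit, we introduce the \emph{bit} that indicates whether the digit has this value. Thus every position $i\in[n]$ has $k=d\cdot2^{\ceil{\kappa/d}}$ bits, and the indicator of an event $x_i=\sigma$ is a product of $d$ of them. We view the bits as functions from $\Sigma^n$ to $\{0,1\}\seq\F_p$.

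Add dummy positions, whose bits are identically zero, until the number of positions is $N=n'\cdot|\cU|^r$ for an integer~$n'$. By~\eqref{eq:sizes}, we can take $N\leq2n$. Identify the positions with $[n']\times\cU^r$. Every bit then has a label
\[
    (\iota,\beta,u_1,\dots,u_r)\in[k]\times[n']\times\cU^r\,.
\]
For $0\leq j\leq r$, a \emph{$j$-cluster} is the set of all bits with given values of $\beta,u_{j+1},\dots,u_r$. Thus a $0$-cluster consists of the bits of one position, and every $(j-1)$-cluster is contained in a $j$-cluster. A \emph{$j$-monomial} is a product of $d_j$ bits, not necessarily distinct, from one $j$-cluster. Since $y^2=y$ for a bit~$y$, a nonempty product of fewer bits from one $j$-cluster is also a $j$-monomial. In particular, every $(j-1)$-monomial is a $j$-monomial.

For $j\in[r]$, a \emph{$j$-line} is a set of $|\cU|$ bits whose labels differ only in $u_j$. For a $j$-line $\ell$ and $u\in\cU$, we write $y_{\ell,u}$ for the bit of $\ell$ with $u_j=u$. There are $kN/|\cU|$ different $j$-lines, and each of them is contained in one $j$-cluster.

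\paragraph{Words.}
We may assume that the set of queries is $\{\pm1\}^\kappa$. Indeed, $m\leq2^\kappa$, so we can add queries whose answer is always zero, and delete their coordinates from $W$ at the end. For every $j\in[r]$, every $j$-line $\ell$, and every $(\Omega,\cA)\in\cP_j$, define the \emph{word}
\[
    v_{\ell,\Omega,\cA}(x,q)=\sum_{A\in\cA}y_{\ell,\Omega\setminus A}(x)\cdot\chi_A(q)\,.
\]
A query $q$ will read the values of all words at $(x,q)$. Let $\cL$ be the set of functions $\Phi\colon\Sigma^n\times\{\pm1\}^\kappa\to\F_p$ such that $\Phi(x,q)$ is determined by $q$ and these values. The set $\cL$ contains all words and all characters, and it is closed under linear combinations and products.

For $0\leq j\leq r$, let $\cF_j$ be the linear span of the functions
\[
    \chi_T(q)\cdot\mu_1(x)\cdots\mu_h(x)\,,\qquad\text{where $|T|\leq\tau_j$ and $\mu_1,\dots,\mu_h$ are $j$-monomials.}
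\]
The following lemma is the main step of the proof. It lowers the degree in the query by subtracting a function that the query can compute.

\begin{lemma}\label{lem:stage}
For every $j\in[r]$ we have $\cF_{j-1}\seq\cL+\cF_j$.
\end{lemma}
\begin{proof}
It suffices to consider one function $\chi_T\mu_1\cdots\mu_h$, where $|T|\leq\tau_{j-1}$ and each $\mu_c$ is a $(j-1)$-monomial. If $|T|\leq\tau_j$, then this function already belongs to $\cF_j$. So assume that $|T|>\tau_j$.

For each $c\in[h]$, the bits of $\mu_c$ lie in one $(j-1)$-cluster. Hence their labels have the same coordinate $u_j$, which we denote by $u^{c}$. Let $U=u^{1}\cup\dots\cup u^{h}$, so that $|U|\leq h\omega$. For all $c\in[h]$ and $b\in[d_j]$ we choose a packing $(\Omega_{c,b},\cA_{c,b})\in\cP_j$ and a set $A_{c,b}\in\cA_{c,b}$ such that
\begin{itemize}
    \item $\Omega_{c,b}\setminus A_{c,b}=u^{c}$, and
    \item the sets $A_{c,b}$ are pairwise disjoint subsets of $T\setminus U$.
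\end{itemize}
These choices can be made one at a time. By~\eqref{eq:stage} and the definition of $a_j$, the number of unused elements of $T\setminus U$ is always at least
\[
    \tau_j-h\omega-hd_ja_j\geq\tau_j-\frac{\tau_j}{100}-\frac{\tau_j}4\geq\frac{\tau_j}{2}\geq\frac{\delta\kappa}4\,,
\]
and so it is at least $\lambda$. Thus \cref{lem:packings} applies to $u^c$ and the set of unused elements.

Fix $c\in[h]$, and write $\mu_c=y_1\cdots y_{d_{j-1}}$. Let $\ell_i$ be the $j$-line through $y_i$, so that $y_i=y_{\ell_i,u^c}$. All the lines $\ell_i$ lie in the $j$-cluster that contains the bits of~$\mu_c$. For $b\in[d_j]$ and $i\in[d_{j-1}]$ we have
\begin{equation}\label{eq:noisy}
    \chi_{A_{c,b}}\cdot v_{\ell_i,\Omega_{c,b},\cA_{c,b}}=y_i+Z_{b,i}\,,\qquad\text{where}\quad Z_{b,i}=\sum_{A\in\cA_{c,b}\setminus\{A_{c,b}\}}y_{\ell_i,\Omega_{c,b}\setminus A}\cdot\chi_{A_{c,b}\sd A}\,.
\end{equation}
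The left-hand side of~\eqref{eq:noisy} belongs to $\cL$. Apply \cref{claim:flat} with $d_{j-1}$ in place of $d$, and recall that $3d_{j-1}=d_j<p$. Substituting the functions~\eqref{eq:noisy} into $P$ shows that
\[
    \mu_c+R_c\in\cL\,,\qquad\text{where}\quad R_c=R(y,Z)\,.
\]

Expand $R_c$ using the definition of $Z_{b,i}$. By \cref{claim:flat}, it is a linear combination of terms $\mu'\chi_{E_c}$ of the following form. The factor $\mu'$ is a nonempty product of at most $d_j$ bits from one $j$-cluster, so it is a $j$-monomial. The set $E_c$ is the symmetric difference of the sets $A_{c,b}\sd A'_b$ over $b\in B$, where $B\seq[d_j]$ has size at least $d_{j-1}$, and $A'_b\in\cA_{c,b}\setminus\{A_{c,b}\}$.

Each set $A_{c,b}\sd A'_b$ is contained in $\Omega_{c,b}=u^c\cup A_{c,b}$, and the sets $A_{c,b}$ are disjoint from each other and from $u^c$. Hence for $b\in B$ we have $E_c\cap A_{c,b}=A_{c,b}\setminus A'_b$, which has size at least $a_j/2$ by the definition of a packing. Writing $A^*_c=\bigcup_bA_{c,b}$, we conclude that
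\begin{equation}\label{eq:deleted}
    E_c\seq u^c\cup A^*_c\qquad\text{and}\qquad|E_c\cap A^*_c|\geq\frac{d_{j-1}a_j}2\geq\frac{\tau_j}{48h}\,,
\end{equation}
where the last inequality uses~\eqref{eq:stage} and $d_j=3d_{j-1}$.

Now let $\Phi=\chi_T\prod_{c\in[h]}(\mu_c+R_c)$, which belongs to $\cL$. The difference $\Phi-\chi_T\mu_1\cdots\mu_h$ is a linear combination of terms $\chi_{T\sd E}\,\mu'_1\cdots\mu'_h$. Here every $\mu'_c$ is a $j$-monomial, and $E$ is the symmetric difference of sets $E_c$ satisfying~\eqref{eq:deleted}, taken over a nonempty set of indices~$c$. The sets $A^*_c$ are pairwise disjoint subsets of $T\setminus U$. Therefore $|E\cap T|\geq\tau_j/(48h)$ and $E\setminus T\seq U$. It follows that
\[
    |T\sd E|=|T|-|E\cap T|+|E\setminus T|\leq\tau_{j-1}-\frac{\tau_j}{48h}+\frac{\tau_j}{100h}\leq\tau_{j-1}-\frac{\tau_j}{100h}=\tau_j\,.
\]
Thus $\Phi-\chi_T\mu_1\cdots\mu_h\in\cF_j$, and so $\chi_T\mu_1\cdots\mu_h\in\cL+\cF_j$.
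\end{proof}

\noindent It remains to combine the stages and to count the words.
\mainthm*
\begin{proof}
Let $\gamma=1/(2d)$. We have $k\leq2d\cdot2^{\kappa/d}$ and $N\leq2n$. By~\eqref{eq:few-packings}, the number of words is
\[
    \sum_{j\in[r]}\frac{kN}{|\cU|}\cdot|\cP_j|\leq3r\kappa\cdot kN\cdot2^{-2\kappa/d}\leq12rd\kappa\cdot n\cdot2^{-\kappa/d}\leq12rd\kappa\cdot n^{1-1/d}\leq n^{1-\gamma}
\]
for large enough $n$. The word $v_{\ell,\Omega,\cA}(x,q)$ depends on $q$ only through the coordinates in $\Omega$, and $|\Omega|\leq2\omega$. Let $z(x)$ consist of one table for each word, listing its values for all $2^{|\Omega|}$ settings of these coordinates. By~\eqref{eq:sizes}, the length of $z(x)$ is $s\leq n^{1-\gamma}\cdot2^{2\omega}\leq n^{1+\eps}$. Let $S_q$ contain the entry of each table that corresponds to $q$, so that $|S_q|\leq n^{1-\gamma}$. Let $W$ be the span of the characters $\chi_T$ with $|T|\leq\delta\kappa$. By~\eqref{eq:sizes}, its dimension is at most $n^\eps$. None of these objects depends on the problem.

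Now let $f$ be a problem of degree $h$. Each summand in~\eqref{eq:degree} equals
\[
    \sum_{\sigma\in\Sigma^h}f_{q,i_1,\dots,i_h}(\sigma)\cdot\prod_{c\in[h]}\mathbf{1}[x_{i_c}=\sigma_c]\,.
\]
Every indicator $\mathbf{1}[x_{i_c}=\sigma_c]$ is a $0$-monomial, and the function $q\mapsto f_{q,i_1,\dots,i_h}(\sigma)$ is a linear combination of characters. Since $\tau_0=\kappa$, we get $f\in\cF_0$. Applying \cref{lem:stage} for $j=1,\dots,r$, we can write $f=\Phi+\Psi$ with $\Phi\in\cL$ and $\Psi\in\cF_r$. By the definition of $\cL$, we have $\Phi(x,q)=g_q(z(x)|_{S_q})$ for some functions~$g_q$. Since $\tau_r\leq\delta\kappa$, the function $q\mapsto\Psi(x,q)$ belongs to $W$ for every~$x$.
\end{proof}

\section{Data structure upper bound}\label{sec:ds}
To turn the sketch into a data structure, we store the error vector by its coordinates in a basis of~$W$. There are so few coordinates that every query can read all of them. We also need to pass from the group $G$ to a large prime field, which we do by counting over the integers.

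\mainthmds*
\begin{proof}
We may assume that $\eps\leq1$ and that $n$ is large. Write $G$ as a product of cyclic groups, and use binary expansions in each factor. This gives elements $e_1,\dots,e_w\in G$, with $w\leq2\log|G|=O(\log n)$, such that every element of $G$ is the sum of a subset of them. Fix one such subset for every element, and expand each summand of~\eqref{eq:degree} accordingly. We obtain
\[
    f(x,q)=\sum_{\nu\in[w]}f^{(\nu)}(x,q)\cdot e_\nu\,,
\]
where $f^{(\nu)}$ is an integer-valued function of the form~\eqref{eq:degree} whose $n^h$ summands take values in $\{0,1\}$. Let $p$ be a prime with $n^h<p\leq2n^h$. Then $f^{(\nu)}\bmod p$ is a problem of degree $h$ with values in $\F_p$, and it determines $f^{(\nu)}$.

Apply \cref{thm:main_sketch} with $\eps/2$ in place of $\eps$. It provides a constant $\gamma'\in(0,1/2]$, a sketch $z$, sets $S_q$, and a subspace $W$. It also provides functions $g^{(\nu)}_q$ for each of the problems $f^{(\nu)}\bmod p$. Fix a basis of~$W$. On input $x$, we store $z(x)$, and for every $\nu\in[w]$ we store the coordinates in this basis of the vector
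\[
    \Bigl(f^{(\nu)}(x,q)-g^{(\nu)}_q\bigl(z(x)|_{S_q}\bigr)\Bigr)_{q\in[m]}\in W\,.
\]
A query $q$ reads $z(x)|_{S_q}$ and all the stored coordinates. For each $\nu$, it reconstructs the $q$th entry of the vector above, and adds $g^{(\nu)}_q(z(x)|_{S_q})$ to it. This yields every $f^{(\nu)}(x,q)$, and hence $f(x,q)$. The cells that are read depend only on~$q$.

An element of $\F_p$ takes $O(\log n)$ bits. Therefore
\[
    s=O\bigl((n^{1+\eps/2}+wn^{\eps/2})\log n\bigr)=O(n^{1+\eps})\quad\text{and}\quad t=O\bigl((n^{1-\gamma'}+wn^{\eps/2})\log n\bigr)=O(n^{1-\gamma'/2})\,,
\]
where the last step uses $\eps/2\leq1/2\leq1-\gamma'$. The theorem follows with $\gamma=\gamma'/2$.
\end{proof}

We close with four applications. In each of them, \cref{thm:main_ds} gives space $O(n^{1+\eps})$ and $O(n^{1-\gamma})$ probes, for every $\eps>0$ and some $\gamma>0$. For the counting problems, $G$ is a cyclic group of large enough polynomial order.
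\begin{itemize}
    \item \emph{Range counting.} Fix any universe of size $\poly(n)$ and any family of $\poly(n)$ subsets of it. The input is a list of $n$ points, and a query asks how many of them lie in a given member of the family. This problem has degree one.
    \item \emph{Exact nearest neighbor search.} Fix any metric space with $\poly(n)$ points. For each query point, order the whole space by the distance from it, and take the prefixes of this order as ranges. Binary search finds the nearest of $n$ input points using $O(\log n)$ range counting queries. This data structure is adaptive.
    \item \emph{$k$SUM-Indexing} (see~\cite{GGHPV20}). The input is a list of $n$ elements of an abelian group of order $\poly(n)$, and a query asks whether a given element is a sum of $k-1$ of them. Counting such representations is a problem of degree $k-1$, so the bound holds for every constant~$k$.
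    \item \emph{Short distances in sparse graphs.} The input is a list of $n$ directed edges on the vertex set $[2n]$, and a query asks whether one given vertex is at distance at most $h$ from another, where $h$ is a constant. Counting the walks of length at most $h$ between two vertices is a problem of degree~$h$.
\end{itemize}

\end{document}
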